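\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\begin{document}

\title{A Riemann--Hurwitz formula for Hodge integrals over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a family of stable curves of genus $g\geq 3$, with $s\geq 2$ singular fibers, over a surface of genus $b$. We show that, up to homotopy, it carries a family of quadratic differentials of degree $2b-2+s$ whose only multiple zeros are negative double zeros. We use this to characterize the families on which $\kappa_1$ has the largest possible degree, and to prove that their monodromy is injective.
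\end{abstract}

\maketitle

\section{Introduction}

Fix $g\geq 3$. Let $\Mbar_g$ be the moduli stack of stable curves of genus $g$, let $\pi$ be its universal curve, and let $\omega$ be the relative dualizing sheaf. The classes
$$
\lambda_1=c_1(\pi_*\omega),\qquad \kappa_1=\pi_*\big(c_1(\omega)^2\big)
$$
and the boundary class $\delta$ satisfy Mumford's relation $12\lambda_1=\kappa_1+\delta$.

In their proof of the Mari\~no--Vafa formula, C.-C.~M.~Liu, K.~Liu and J.~Zhou \cite{LLZ} integrated Hodge classes over the whole moduli space by relating them to branched covers of $\bP^1$. This paper concerns integrals over two-dimensional cycles, that is, over families of curves. We express the integral of $\kappa_1$ through the number of branch points of a covering of the base.

Let $B$ be a closed connected oriented surface of genus $b$, and let $S\subset B$ be a set of $s$ points. We always assume that
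$$
\chi=2b-2+s>0 .
$$
A \emph{stable fibration} is a continuous orbifold map $f:B\to\Mbar_g$ which meets the boundary exactly at $S$, and which is holomorphic near each point of $S$ in some oriented local coordinate. Algebraic families with smooth general fiber are examples, and so are relatively minimal Lefschetz fibrations. We write $\kappa(f)$, $\lambda(f)$ and $\delta(f)$ for the integrals of $\kappa_1$, $\lambda_1$ and $\delta$ over $B$. Two stable fibrations over $(B,S)$ are \emph{equivalent} if they have the same monodromy
$$
\rho:\pi_1(B\setminus S)\to\Mod_g .
$$
They are then homotopic (Lemma \ref{equiv}).

For algebraic families one has
$$
\lambda(f)\leq \frac g2\,\chi,\qquad \kappa(f)\leq (2g-2)\chi .
$$
The first inequality is due to Arakelov and Faltings \cite{Ara,Fal}, and the second to Vojta \cite{Voj}. Tan \cite{Tan} and K.~Liu \cite{Liu} proved that the second is strict. For $s=0$, bounds which do not assume that $f$ is holomorphic appear in \cite{Kot,Ham}. These results leave open which families are extremal.

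A \emph{family of quadratic differentials} on $f$ is a complex line bundle $M$ on $B$ together with a continuous, fiberwise injective bundle map
$$
q:M\to f^*\pi_*\omega^2
$$
whose nonzero values vanish at no node. Its \emph{degree} is $\deg M$. Suppose that the differential over $x\in B\setminus S$ has exactly one multiple zero, and that this zero is double. Near it the family has the form $(z^2-a)\,dz^2$, where $a$ is a continuous function on a neighborhood of $x$. We call the double zero \emph{negative} if $x$ is an isolated zero of $a$ with winding number $-1$.

\begin{Theorem}\label{main}
Let $f$ be a stable fibration with $s\geq 2$. Then some fibration equivalent to $f$ carries a family of quadratic differentials of degree $\chi$ whose zeros are all simple, apart from finitely many negative double zeros. If $D$ is the number of these, then
\begin{equation}\label{RH}
6\kappa(f)=10(g-1)\chi-D .
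\end{equation}
\end{Theorem}

The zeros thus form a covering of $B$ of degree $4g-4$ with $D$ simple branch points. A signed count of branch points is easy to obtain for any generic family. The content of the theorem is that all signs can be made equal. When $D=0$ there are therefore no branch points at all, and this describes the extremal families.

\begin{Theorem}\label{extremal}
Every stable fibration satisfies
\begin{equation}\label{ineq}
\kappa(f)\leq \tfrac53(g-1)\chi .
\end{equation}
\begin{itemize}
\item[(i)] If $s\geq 2$, equality holds if and only if some equivalent fibration carries a family of quadratic differentials of degree $\chi$ with only simple zeros. The zeros then form an unbranched multisection of degree $4g-4$.
\item[(ii)] For every $s$, equality implies that $\rho$ is injective.
\end{itemize}
\end{Theorem}

Equality occurs in every genus, on Hurwitz spaces of covers of $\bP^1$ with four branch points. Together with a recent theorem of Bakker and Grushevsky \cite{BG}, this gives the asymptotically optimal form of Arakelov's inequality outside a divisor.

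\begin{Theorem}\label{hodge}
There is a constant $C$, and for every large $g$ a divisor $E_g\subset\Mbar_g$, such that every algebraic stable fibration not contained in $E_g$ satisfies
$$
\lambda(f)\leq\Big(\frac5{36}+\frac{C}{(\log g)^2}\Big)(g-1)\chi .
$$
The algebraic stable fibrations with $\lambda(f)>\frac5{36}(g-1)\chi$ have dense union in $\Mbar_g$.
\end{Theorem}

To prove Theorem \ref{main} we triangulate the base and label each vertex by a measured foliation. A triple of foliations determines a loop of quadratic differentials with simple zeros. The theorem then reduces to two statements.
\begin{itemize}
\item[(a)] Every such loop bounds a disc with only negative double zeros.
\item[(b)] Next to a singular fiber, most choices of labels give a disc with no double zero.
\end{itemize}
The sign in (a) has an elementary source. When a flat surface is rotated, all of its saddle connections pass through the horizontal direction in the same sense.

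Several ideas come from elsewhere. The class of the discriminant of quadratic differentials was computed by Korotkin and Zograf \cite{KZ}. The value of $\kappa$ on the examples of Section \ref{hurwitz} is known from the theory of Teichm\"uller curves \cite{CM,EKZ}. Rotating a differential across its saddle directions is the basic operation in \cite{BS}, and the sign argument is modeled on Keller's green sequences \cite{Kel}. Theorem \ref{extremal} is an analogue of the results on representations of maximal Euler class or Toledo invariant \cite{Gol,BIW}.

The results have definite limits. They give no new evaluation of Hodge integrals over the whole moduli space. The differential in Theorem \ref{main} depends only continuously on the base, and we do not prove that an extremal algebraic family is a Teichm\"uller curve. Nor do we determine the best constant in Arakelov's inequality for families inside $E_g$.

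Sections \ref{disc} and \ref{fol} collect what we need about the discriminant and about measured foliations. Statement (a) is proved in Section \ref{tri}, with one lemma postponed to Appendix \ref{app}. Statement (b) is proved in Section \ref{cusp}, and Theorem \ref{main} in Section \ref{proof}. Section \ref{hurwitz} constructs the extremal examples, and Section \ref{final} proves Theorems \ref{extremal} and \ref{hodge}.

\section{The Discriminant}\label{disc}

Let $\cT$ be the Teichm\"uller space of genus $g$, and put
$$
N=10(g-1).
$$

\begin{lemma}\label{equiv}
Equivalent stable fibrations are homotopic as maps to $\Mbar_g$.
\end{lemma}

\begin{proof}
Since $\cT$ is contractible, we may assume that the two maps agree outside small discs around the points of $S$. The monodromy around such a point determines its vanishing cycles. Over the disc, both maps lift to the Bers deformation space of this system of curves, and the lifts agree on the boundary circle. This space is a cell \cite{Ber,HK}, so the lifts are homotopic relative to the boundary.
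\end{proof}

Let $q$ be a holomorphic section of $\omega^2$ on a family of stable curves. Assume that $q$ is nonzero on each fiber and vanishes at no node. Its divisor $Z$ is finite and flat of degree $4g-4$ over the base, and the fiberwise derivative $dq$ is a section of $\omega^3|_Z$. The section $q$ identifies the norm of $\omega^3|_Z$ with the Deligne pairing
$$
\langle\omega^2,\omega^3\rangle=\langle\omega,\omega\rangle^{\otimes 6},
$$
whose first Chern class is $6\kappa_1$ \cite{Del}. Let $\Disc(q)$ be the norm of $dq$. It vanishes exactly where $q$ has a multiple zero.

Replace $q$ by $cq$. The norm of $dq$ is multiplied by $c^{4g-4}$, and the identification is multiplied by $c^{6g-6}$. Hence
$$
\Disc(cq)=c^N\Disc(q).
$$
Applying the construction to the universal differential and pulling back gives the following.

\begin{proposition}\label{count}
The discriminant of a family of quadratic differentials on $f$ is a continuous section of $f^*\langle\omega,\omega\rangle^{\otimes6}\otimes M^{-N}$. If the only multiple zeros of the family are $D$ negative double zeros, then
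$$
6\kappa(f)=N\deg M-D .
$$
\end{proposition}

The second assertion uses the local model of a double zero, which we record for later use. Let $p$ be a quadratic differential with a double zero on a smooth curve. The differentials close to $p$, on nearby curves, have the form $(z^2-a)\,dz^2$ near that zero, with $z$ and $a$ depending holomorphically on the differential \cite{HM}. For $a\neq0$ the segment joining $\pm\sqrt a$ is a saddle connection, with period
\begin{equation}\label{w}
w=\int_{-\sqrt a}^{\sqrt a}\sqrt{z^2-a}\;dz=\pm\frac{\pi i a}{2}.
\end{equation}
If $p$ has no other multiple zero, then $\Disc$ is a unit times $w$. Moreover $dw\neq0$ at $p$, because the bicanonical system has no base point.

\section{Measured Foliations}\label{fol}

\subsection{Foliations and differentials}
Let $\cQ$ be the bundle of nonzero holomorphic quadratic differentials over $\cT$, and let $\cQ_1\subset\cQ$ consist of those with simple zeros. Let $\MF$ be the space of nonzero measured foliations up to isotopy and Whitehead moves \cite{FLP}. A Whitehead move collapses a saddle connection joining two distinct singularities, or reverses such a collapse. We use two theorems.

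\begin{itemize}
\item[(F1)] (Hubbard--Masur \cite{HM}.) For $X\in\cT$ and $F\in\MF$ there is a unique differential $q_F(X)$ on $X$ with horizontal foliation $F$. The resulting map $\cT\times\MF\to\cQ$ is a homeomorphism.
\item[(F2)] (Gardiner--Masur \cite{GM}.) Taking horizontal and vertical foliations is a homeomorphism from $\cQ$ onto the open set of filling pairs in $\MF\times\MF$. We write $q(F,G)$ for its inverse. Thus $q(G,F)=-q(F,G)$.
\end{itemize}

Put
$$
\Lambda(F)=\{q_F(X):X\in\cT\}\cong\cT .
$$
Call $F$ \emph{regular} if it has a representative with only three-pronged singularities and no saddle connection. No Whitehead move applies to this representative, so $\Lambda(F)\subset\cQ_1$.

Let $\cG$ be the set of regular, uniquely ergodic foliations. It is invariant under $\Mod_g$. For $q\in\cQ_1$, the foliation in almost every direction lies in $\cG$ \cite{KMS}. So $\cG$ is dense and contains uncountably many projective classes. A foliation in $\cG$ has positive intersection number with every foliation not proportional to it \cite{Ree}, and hence forms a filling pair with it.

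\subsection{Periods}
For $q\in\cQ_1$, let $H_1^-$ be the anti-invariant rational homology of the double cover on which $\sqrt q$ is defined. The \emph{period} of a class in $H_1^-$ is half the integral of $\sqrt q$ over it. The periods of a basis are local coordinates on $\cQ_1$, which has complex dimension $6g-6$. A saddle connection $\sigma$ lifts to a class $\hat\sigma\in H_1^-$ whose period is the holonomy vector of $\sigma$, up to sign.

\begin{lemma}\label{leaf}
Let $F\in\MF$. Along a path in $\Lambda(F)\cap\cQ_1$, the imaginary parts of all periods are constant, and the horizontal foliation changes only by isotopy.
\end{lemma}

\begin{proof}
Let $p\in\Lambda(F)\cap\cQ_1$. Triangulate $p$ by saddle connections, including all horizontal ones. A small change in the real parts of the periods deforms the triangles by affine maps which preserve $|dy|$. This injects an open subset of $\bR^{6g-6}$ continuously into $\Lambda(F)\cong\bR^{6g-6}$. By invariance of domain, the image is a neighborhood of $p$ in $\Lambda(F)$.
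\end{proof}

\section{Triangles}\label{tri}

\subsection{The index of a triple}
Let $\bP\cQ=\cQ/\bC^*$ and $\bP\cQ_1=\cQ_1/\bC^*$, and let $M$ be the tautological line bundle on $\bP\cQ$. For regular $F$, let $A_F\subset\bP\cQ_1$ be the image of $\Lambda(F)$. It is homeomorphic to $\cT$, and $q_F^2$ is a nowhere vanishing section of $M^2$ over it. For a filling pair of regular foliations put
$$
x_{FG}=x_{GF}=[q(F,G)]\in A_F\cap A_G .
$$
At this point $q_F=-q_G$, so the sections $q_F^2$ and $q_G^2$ agree.

Let $F,G,H$ be regular and pairwise filling. A \emph{triangle} $\Delta(F,G,H)$ is a loop which runs from $x_{HF}$ to $x_{FG}$ in $A_F$, then to $x_{GH}$ in $A_G$, and then back in $A_H$. Each side is unique up to homotopy in the space containing it. The three sections give a trivialization of $M^2$ along the loop, which we call the \emph{framing}. The \emph{degree} of a disc in $\bP\cQ$ bounded by the triangle is the winding number of the framing against a trivialization of $M^2$ over the disc.

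Trivialize $\langle\omega,\omega\rangle$ continuously over $\cT$, so that $\Disc$ becomes a function on $\cQ$. For regular $F$, the function $\Disc(q_F)$ has a continuous logarithm $\ell_F$ on $A_F$. Since $N$ is even,
$$
\mu(F,G)=\frac{(\ell_F-\ell_G)(x_{FG})}{2\pi i}
$$
is an integer, and $\mu(G,F)=-\mu(F,G)$. The winding number of the discriminant along $\Delta(F,G,H)$ is $\mu(F,G)+\mu(G,H)+\mu(H,F)$. Define
$$
d(F,G,H)=\frac N2-\mu(F,G)-\mu(G,H)-\mu(H,F).
$$
Antisymmetry of $\mu$ gives
\begin{gather}
d(F,G,H)+d(G,F,H)=N,\label{anti}\\
d(F_1,F_2,G)+d(F_2,F_3,G)=d(F_1,F_3,G)+d(F_1,F_2,F_3).\label{cocycle}
\end{gather}

Suppose that the triangle bounds a disc of degree $1$ whose only multiple zeros are $m$ negative double zeros. Lift the disc to a map $h$ into $\cQ$. On the boundary the framing is $uh^2$, where the function $u$ has winding number $1$. The winding number of the discriminant along the triangle is that of $u^{N/2}\Disc(h)$, which is $N/2-m$. Therefore
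\begin{equation}\label{md}
m=d(F,G,H).
\end{equation}

\subsection{Saddle directions}
Call $q_0\in\cQ_1$ \emph{generic} if any two classes in $H_1^-$ whose periods are linearly dependent over $\bR$ are linearly dependent over $\bQ$. In period coordinates this excludes countably many real quadrics. Put
$$
q_\theta=e^{2i\theta}q_0,
$$
and let $H_\theta$ be the horizontal foliation of $q_\theta$. The periods of $q_\theta$ are $e^{i\theta}$ times those of $q_0$. For all but countably many $\theta$ the foliation $H_\theta$ is regular, and we then call $\theta$ regular.

The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{wall}
Let $q_0$ be generic, let $\theta_0\in\bR$, and put $\Lambda=\Lambda(H_{\theta_0})$. Suppose that $\Lambda\cap\cQ_1$ is not connected. Then the following hold.
\begin{itemize}
\item[(i)] The differential $q_{\theta_0}$ has exactly one horizontal saddle connection $\sigma$.
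\item[(ii)] The set $\Lambda\cap\cQ_1$ has two components, $\Lambda_+\ni q_{\theta_0}$ and $\Lambda_-$.
\item[(iii)] Their closures share a point $p_0$. It has exactly one multiple zero, this zero is double, and the function $w$ of \eqref{w} is real on $\Lambda$ near $p_0$.
\end{itemize}
\end{lemma}

\subsection{Negative discs}

\begin{proposition}\label{negative}
Let $F,G,H\in\cG$ be pairwise nonproportional. Then $\Delta(F,G,H)$ bounds a disc of degree $1$ whose only multiple zeros are $d(F,G,H)$ negative double zeros. In particular
$$
0\leq d(F,G,H)\leq N .
$$
\end{proposition}

\begin{proof}
By \eqref{md} and \eqref{anti}, it is enough to construct a disc of degree $1$ whose only multiple zeros are finitely many negative double zeros.

\smallskip
\emph{Step 1: a perturbation.} Choose $q_0$ close to $q(F,H)$, on a surface $X_0$, such that $q_0$ is generic, the values $0$ and $\pi/2$ are regular, and $[q_0]\notin A_G$. Each condition excludes a meager set. By (F1) and (F2) there is a triangle $\Delta(H_0,G,H_{\pi/2})$ which is uniformly close to the given one, and whose framing is also close. The two loops bound a thin annulus in $\bP\cQ_1$, and attaching this annulus does not change degrees. So it suffices to treat the new triangle.

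Since $[q_0]\notin A_G$, no $H_\theta$ is proportional to $G$. Hence $q(H_\theta,G)$ is defined and continuous for all $\theta$. It lies in $\cQ_1$ because $G$ is regular. Let $Y_\theta\in\cT$ be its underlying surface.

For regular values $\alpha<\beta$, a \emph{rectangle} over $[\alpha,\beta]$ is a continuous map $h:[0,1]\times[\alpha,\beta]\to\cQ$ with
$$
h(0,\theta)=q_\theta,\quad h(1,\theta)=q(H_\theta,G),\quad
h(r,\alpha)\in\Lambda(H_\alpha),\quad h(r,\beta)\in\Lambda(H_\beta).
$$
We orient it by $dr\wedge d\theta$. Its boundary lies in $\cQ_1$. Call it \emph{good} if its only multiple zeros are finitely many negative double zeros.

\smallskip
\emph{Step 2: thin rectangles.} We show that every $\theta_0$ has a neighborhood $J$ such that a good rectangle exists over every subinterval of $J$ with regular endpoints.

Choose a path in $\Lambda=\Lambda(H_{\theta_0})$ from $q_{\theta_0}$ to $q(H_{\theta_0},G)$. Extend its projection to $\cT$ to a continuous map $X(r,\theta)$ with $X(0,\theta)=X_0$ and $X(1,\theta)=Y_\theta$. Set
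$$
h(r,\theta)=q_{H_\theta}\big(X(r,\theta)\big).
$$
If the path can be chosen in $\cQ_1$, then $h([0,1]\times J)\subset\cQ_1$ for small $J$, and we are done.

Otherwise Lemma \ref{wall} applies, and $q(H_{\theta_0},G)\in\Lambda_-$. Let $U\subset\cQ$ be a small polydisc around $p_0$ having $w$ as a coordinate, so that $U\cap\cQ_1=\{w\neq0\}$. Choose the path so that its first third lies in $\Lambda_+$, its middle third in $\Lambda\cap U$, and its last third in $\Lambda_-$. The values of $w$ at $r=1/3$ and $r=2/3$ are real and nonzero. Fix the sign in \eqref{w} so that the first value is positive. For small $J$ we then have:
\begin{itemize}
\item $h$ maps the first and last thirds of $[0,1]\times J$ into $\cQ_1$, and the middle third into $U$;
\item $\re w>0$ along $r=1/3$, and $\re w\neq0$ along $r=2/3$.
\end{itemize}

At $h(1/3,\theta_0)$ the saddle connection with period $w$ is horizontal. By Lemmas \ref{leaf} and \ref{wall}(i), it is the continuation of $\sigma$. Its period stays real and nonzero along the first third of the path, so its period at $q_{\theta_0}$ is the length $|\sigma|$. Its period at $q_\theta$ is then $e^{i(\theta-\theta_0)}|\sigma|$. For regular $\theta\in J$, Lemma \ref{leaf} applies to the whole path $r\mapsto h(r,\theta)$ and gives
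\begin{equation}\label{sign}
\im w\big(h(r,\theta)\big)=|\sigma|\sin(\theta-\theta_0),\qquad \tfrac13\leq r\leq\tfrac23 .
\end{equation}

Let $\alpha<\beta$ be regular values in $J$. They differ from $\theta_0$, which is not regular. Follow $w$ counterclockwise around the boundary of $[1/3,2/3]\times[\alpha,\beta]$. If $\theta_0\notin(\alpha,\beta)$, or if $\re w>0$ along $r=2/3$, then $w$ misses a half-axis and has winding number $0$. In the remaining case, \eqref{sign} shows that $w$ passes successively through the lower, left, upper and right half-planes. Its winding number is then $-1$.

The winding number of $w$ identifies $\pi_1(U\cap\cQ_1)$ with $\bZ$. We can therefore change $h$ in the interior of the middle third so that it either avoids $\{w=0\}$ or meets it in one negative double zero. The resulting rectangle is good.

\smallskip
\emph{Step 3: gluing.} By compactness we can subdivide $[0,\pi/2]$ at regular values so that each subinterval carries a good rectangle. At a subdivision point $\theta$, the two adjacent sides are paths with the same endpoints in the contractible space $\Lambda(H_\theta)\subset\cQ_1$. Inserting homotopies between them gives a good rectangle $h$ over $[0,\pi/2]$, up to reparametrization of the sides $r=0$ and $r=1$.

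Project $h$ to $\bP\cQ$. The side $r=0$ collapses to the point $[q_0]$, and the other three sides form $\Delta(H_0,G,H_{\pi/2})$. On those three sides the framing equals $h^2$. On the collapsed side it equals $q_0^2=e^{-4i\theta}h^2$, and $\theta$ runs from $\pi/2$ down to $0$. So the disc has degree $1$.
\end{proof}

\section{Singular Fibers}\label{cusp}

\subsection{A model near a singular fiber}
Consider a singular fiber of a stable fibration. Let $\gamma_j$ be its vanishing cycles, and let $uv=t^{n_j}$ be the local equations of its nodes. The counterclockwise monodromy $T$ is the product of the $n_j$-th powers of the Dehn twists about the $\gamma_j$.

Choose $F\in\cG$ and put $c_j=i(F,\gamma_j)>0$. The differential
$$
q\Big(\sum_j n_jc_j\gamma_j,\;F\Big)
$$
lies in $\cQ_1$, because $F$ is regular. It is a union of horizontal cylinders, of circumferences $c_j$ and heights $n_jc_j$. Let $x+iy$ be its flat coordinate. For $\im\tau>0$ and $a\in\bZ$ put
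$$
p_\tau=(dx+\tau\,dy)^2\in\cQ_1,\qquad F_a=|dx+a\,dy| .
$$
The shear $(x,y)\mapsto(x+y,y)$ twists the $j$-th cylinder $n_j$ times. So the surfaces $X_\tau$ underlying $p_\tau$, together with $p_\tau$, descend to a holomorphic family over the punctured disc with coordinate $t=e^{2\pi i\tau}$. On the $j$-th cylinder put
$$
u=e^{2\pi i(x+\tau y)/c_j},\qquad v=t^{n_j}/u .
$$
Then $p_\tau$ is a nonzero constant times $(du/u)^2$. The family therefore extends across $t=0$ with nodes $uv=t^{n_j}$. The differential also extends, with simple zeros and without vanishing at the nodes. In particular this family has monodromy $T$, and
$$
Tp_\tau=p_{\tau+1},\qquad TF_a=F_{a+1}.
$$
Since $F_0=F$, all $F_a$ lie in $\cG$. They are pairwise nonproportional.

For $c=(a-\bar\tau)/\im\tau$ we have $\im\big(c\,(dx+\tau\,dy)\big)=dx+a\,dy$. Hence
\begin{equation}\label{flat}
q_{F_a}(X_\tau)=\Big(\frac{\bar\tau-a}{\im\tau}\Big)^2p_\tau .
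\end{equation}
So $[p_\tau]$ lies in every $A_{F_a}$. Put $\varphi_a=\arg(\tau-a)\in(0,\pi)$. The section $q_{F_a}^2$ has argument $-4\varphi_a$ relative to $p_\tau^2$. For $a<a'$, the point $x_{F_aF_{a'}}$ is given by
$$
\tau=\frac{a+a'}2+i\,\frac{a'-a}2,
$$
and there $\varphi_{a'}-\varphi_a=\pi/2$.

We call the disc $|t|\leq e^{-\pi}$, with this family on it, the \emph{cap}. Its counterclockwise boundary is the segment from $\tau=a-\frac12+\frac i2$ to $\tau=a+\frac12+\frac i2$. This is a path in $A_{F_a}$ from $x_{F_{a-1}F_a}$ to $x_{F_aF_{a+1}}$, and we frame it by $q_{F_a}^2$.

\begin{lemma}\label{cap}
The cap has degree $1$.
\end{lemma}

\begin{proof}
The section $p_\tau^2$ trivializes $M^2$ over the cap. Along the boundary $\varphi_a$ decreases from $3\pi/4$ to $\pi/4$, so $-4\varphi_a$ increases by $2\pi$.
\end{proof}

\subsection{Triangles with no double zero}

\begin{proposition}\label{clean}
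Let $G\in\cG$ be proportional to no $F_a$. For all but at most $N$ integers $a$, the triangle $\Delta(F_{a+1},F_a,G)$ bounds a disc of degree $-1$ in $\bP\cQ_1$.
\end{proposition}

\begin{proof}
Let $a<a'<a''$. The triangle $\Delta(F_a,F_{a'},F_{a''})$ can be drawn and filled in the upper half-plane of $\tau$. The total change in the argument of its framing is
$$
-4\Big(-\frac\pi2-\frac\pi2+\frac\pi2\Big)=2\pi .
$$
So this disc has degree $1$, and $d(F_a,F_{a'},F_{a''})=0$ by \eqref{md}. Now \eqref{cocycle} and Proposition \ref{negative} give
$$
\sum_{a=-k}^{k-1}d(F_a,F_{a+1},G)=d(F_{-k},F_k,G)\leq N
$$
for every $k\geq1$. The summands are nonnegative integers, so at most $N$ of them are nonzero. When $d(F_a,F_{a+1},G)=0$, the disc of Proposition \ref{negative} lies in $\bP\cQ_1$. Reversing its orientation gives the required disc.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

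\subsection{The triangulation}
Choose an ideal triangulation of $B\setminus S$. It has $2\chi$ triangles, which we call \emph{ordinary}. Since $s\geq2$, each $p\in S$ is joined by an edge to some $p'\neq p$. Treat the points of $S$ one at a time. Double such an edge, and remove from the resulting bigon an open disc whose boundary passes through the vertex $p$. What is left of the bigon is a new triangle.

We obtain a triangulated compact surface $B_0$, which we identify with the complement of small discs around $S$. It has one vertex $v_p$ on each boundary circle, and no other vertices. Besides the ordinary triangles it has $s$ \emph{boundary triangles}. The boundary triangle at $p$ has the circle around $p$ as one side, and its opposite vertex is $v_{p'}$ with $p'\neq p$.

\subsection{The labels}
A mapping class multiplies at most one projective class of $\cG$ by a factor greater than $1$. Indeed, it preserves intersection numbers, and two distinct classes have positive intersection number. The same holds for factors less than $1$. Since $\Mod_g$ is countable, we can choose foliations $F^p\in\cG$, for $p\in S$, with two properties: their projective classes lie in distinct $\Mod_g$-orbits, and no mapping class multiplies an $F^p$ by a factor other than $1$.

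Apply Section \ref{cusp} to $F^p$ and to the monodromy $T_p$ around $p$, based at a chosen lift $\tilde v_p$ of $v_p$ to the universal cover $\tilde B_0$. This gives foliations $F^p_a=T_p^aF^p$ and a cap.

Given integers $(a_p)_{p\in S}$, label $\tilde v_p$ by $F^p_{a_p}$, and extend the labels $\rho$-equivariantly. Any two labels are equal or nonproportional. The boundary orientation of $B_0$ is clockwise around $p$. So a suitable lift of the boundary triangle at $p$ has labels
$$
\big(F^p_{a_p+1},\;F^p_{a_p},\;G_p\big)
$$
in counterclockwise order. Here $G_p$ lies in the orbit of $F^{p'}$ and does not depend on $a_p$.

When the other integers are fixed, Proposition \ref{clean} excludes at most $N$ values of $a_p$. A box in $\bZ^s$ with $L$ values on each side therefore contains at most $sNL^{s-1}$ excluded points. Taking $L>sN$, we find labels for which the conclusion of Proposition \ref{clean} holds at every boundary triangle.

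\subsection{The family}
We construct a $\rho$-equivariant map $\tilde B_0\to\bP\cQ$. The deck group acts freely on the cells, so it is enough to make choices on orbit representatives.

Send the midpoint of an edge with labels $F\neq G$ to $x_{FG}$. If both labels equal $F$, send it to any point of $A_F$. In each triangle join the three midpoints. This divides $\tilde B_0$ into middle triangles and one polygon around each vertex. Send the side of a middle triangle which faces a vertex labeled $F$ to a path in $A_F$. Fill the middle triangles as follows.
\begin{enumerate}
\item In a boundary triangle, use the disc of Proposition \ref{clean}. It has degree $-1$ and no multiple zero.
\item In an ordinary triangle with three distinct labels, use the disc of Proposition \ref{negative}. It has degree $1$, and its multiple zeros are negative double zeros.
\item In an ordinary triangle with a repeated label $F$, all three paths can be taken in $A_F$. If a second label $G$ occurs, the path facing it is constant at $x_{FG}$. Fill inside $A_F$. The framing $q_F^2$ extends over this disc, so it has degree $0$.
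\end{enumerate}

The polygon around $\tilde v_p$ has one further side, on the boundary of $\tilde B_0$. Send it to the boundary path of the cap, with $a=a_p$. The whole boundary of the polygon now maps to the contractible space $A_{F^p_{a_p}}\subset\bP\cQ_1$, and we fill it there.

This gives a family of curves with quadratic differentials over $B_0$, with monodromy $\rho$. On each boundary circle it agrees with the cap. Gluing in the caps gives a stable fibration equivalent to $f$. It carries a family of quadratic differentials whose only multiple zeros are finitely many negative double zeros.

\subsection{The degree}
The sections $q_F^2$ fit together to trivialize $M^2$ over the union of the polygons. So $2\deg M$ is the sum of the degrees of the middle triangles and of the caps. By the list above and Lemma \ref{cap},
$$
2\deg M\leq 2\chi-s+s=2\chi .
$$

If $\deg M<\chi$, choose a smooth fiber $C$ on which the differential has simple zeros. Take a general line through this differential in $\bP H^0(C,\omega_C^2)$. Since $\omega_C^2$ is very ample, the line meets the discriminant transversally in $N$ points, each having a single double zero. With the reversed orientation, the line has $\deg M=1$ and its double zeros are negative. Taking the connected sum of $B$ with this sphere raises $\deg M$ by one, and changes neither $(B,S)$ nor the monodromy.

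After finitely many such steps $\deg M=\chi$. Formula \eqref{RH} now follows from Proposition \ref{count} and Lemma \ref{equiv}. \qed

\section{Hurwitz Spaces}\label{hurwitz}

\begin{proposition}\label{examples}
The algebraic stable fibrations with $s\geq3$ and $\kappa(f)=\frac53(g-1)\chi$ have dense union in $\Mbar_g$.
\end{proposition}

\begin{proof}
Differentials with periods in $\bQ(i)$ are dense in $\cQ_1$, so their underlying curves are dense in moduli. Let $(C,q)$ be one of them. Scale $q$ so that all saddle connections have holonomy in $\bZ[i]$. The flat coordinate, measured from a zero, is then defined up to $z\mapsto\pm z+m$ with $m\in\bZ[i]$. It gives a map
$$
C\to(\bC/\bZ[i])/\pm1\;\cong\;\bP^1
$$
which is branched over four points. Over these points the ramification index is $3$ at the zeros of $q$, and $2$ elsewhere.

Place the branch points at $0,1,\infty,t$ and let $t$ vary. We get a family of covers over a connected finite unramified cover of $\bP^1\setminus\{0,1,\infty\}$. After a further such cover, the family extends to a family of admissible covers over a complete curve $B$ \cite{HaM}. Let $S$ be the preimage of $\{0,1,\infty\}$ under the branch morphism $B\to\Mbar_{0,4}$. This morphism has degree $\chi$.

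On $\Mbar_{0,4}$, the quadratic differentials with simple poles at the marked points form the logarithmic cotangent line bundle, which has degree $1$. A generator is
$$
\frac{dx^2}{x(x-1)(x-t)},
$$
and its limits on the singular fibers have no zeros. At a point of ramification index $m$, the pull-back vanishes to order $m-2$. So the pull-back has only simple zeros, and it vanishes at no node.

It follows that every unstable component of a fiber is a rational curve with two nodes and no zero. Contracting these components gives a stable fibration which contains $C$ and is singular exactly over $S$. It carries a family of quadratic differentials of degree $\chi$ with simple zeros. Proposition \ref{count} gives $6\kappa(f)=N\chi$.
\end{proof}

\section{Proofs of Theorems \ref{extremal} and \ref{hodge}}\label{final}

A finite connected cover of $B\setminus S$ extends to a branched cover of $B$. Pulling back a stable fibration along it multiplies both $\kappa$ and $\chi$ by the degree.

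\begin{proof}[Proof of Theorem \ref{extremal}]
Suppose first that $s\geq2$. Then \eqref{ineq} follows from \eqref{RH}, and equality forces $D=0$. Conversely, a family of degree $\chi$ with simple zeros gives equality, by Proposition \ref{count} and Lemma \ref{equiv}. Its zeros avoid the nodes, so they form an unbranched covering of $B$. This proves (i).

Suppose next that $s\leq1$. Then $b\geq1$, so $B$ has a connected unramified cover of every degree $k$. Fix a fibration $f_0$ from Proposition \ref{examples}, with invariants $\kappa_0$ and $\chi_0$. Form the fiber sum of $f_0$ with the pull-back of $f$. It has at least three singular fibers, so
$$
k\,\kappa(f)+\kappa_0\leq\tfrac53(g-1)(k\chi+\chi_0+2).
$$
Letting $k\to\infty$ proves \eqref{ineq}.

For (ii), assume that equality holds and that $\rho(\gamma)=1$ for some $\gamma\neq1$. The monodromy around each point of $S$ has infinite order, so $\gamma$ is not peripheral. We may pass to finite covers, since these preserve equality. By Scott's theorem \cite{Sco} we may therefore assume that $\gamma$ is a simple closed curve.

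If $\gamma$ separates, then each side has positive genus or at least two punctures. There is then a double cover which is trivial over $\gamma$ and connected over each side, and the lifts of $\gamma$ do not separate it. So we may assume that $\gamma$ is nonseparating. By cutting along $\gamma$ and gluing three copies cyclically, we may also assume that $\chi\geq3$.

The monodromy along $\gamma$ is trivial, so $f$ can be deformed to be constant on an annulus around $\gamma$. Replace this annulus by two discs. The result is a stable fibration over a connected surface, with the same $\kappa$ and with $\chi$ replaced by $\chi-2>0$. This contradicts \eqref{ineq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}]
By \cite[Theorem 1.1]{BG} there is a constant $C'$ such that, for every $g$, some effective $\bQ$-divisor on $\Mbar_g$ has class
$$
a\lambda_1-\delta,\qquad a\leq \frac{C'}{(\log g)^2}.
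$$
Let $E_g$ be its support. An algebraic fibration not contained in $E_g$ has $\delta(f)\leq a\lambda(f)$. Mumford's relation and \eqref{ineq} give
$$
(12-a)\lambda(f)\leq\kappa(f)\leq\tfrac53(g-1)\chi,
$$
which proves the first assertion. The fibrations of Proposition \ref{examples} have $\delta(f)>0$. For them $12\lambda(f)>\frac53(g-1)\chi$, which proves the second.
\end{proof}

\appendix
\section{Saddle Connections}\label{app}

We prove Lemma \ref{wall} after two preparatory lemmas.

\begin{lemma}\label{indep}
Let $q\in\cQ_1$ be generic, and let $\sigma,\sigma'$ be parallel saddle connections, each joining two distinct zeros. Then they have the same pair of endpoints.
\end{lemma}

\begin{proof}
Suppose not. Then $\sigma\cup\sigma'$ is a forest, and some endpoint $x$ of $\sigma$ does not lie on $\sigma'$. There are $4g-4\geq8$ zeros, so some zero $z$ lies on neither. Join $z$ to $x$ by an embedded arc $\eta$ which avoids the other zeros and meets $\sigma\cup\sigma'$ only at $x$. The preimage of $\eta$ in the double cover is a closed curve. It has intersection number $\pm1$ with $\hat\sigma$ and $0$ with $\hat\sigma'$. Since $\hat\sigma'$ has nonzero period, the classes $\hat\sigma$ and $\hat\sigma'$ are independent over $\bQ$. This contradicts genericity.
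\end{proof}

\begin{lemma}\label{convex}
Let $p,p'\in\Lambda(H)\cap\cQ_1$ have isotopic horizontal foliations with no cycle of saddle connections. Then $p$ and $p'$ are joined by a path in $\Lambda(H)\cap\cQ_1$.
\end{lemma}

\begin{proof}
In the absence of cycles of saddle connections, every infinite half-leaf is dense \cite{FLP}. Choose short vertical segments $I\subset p$ and $I'\subset p'$ of equal length, which start at corresponding zeros and lie in corresponding sectors. Choose the length so that their free ends lie on no separatrix. After sliding along leaves, we may assume that the isotopy carries $I$ to $I'$.

Draw the horizontal saddle connections of $p$. Prolong all other horizontal separatrices, and both half-leaves through the free end of $I$, until they meet $I$. This cuts $p$ into rectangles with vertical sides on $I$. The same construction on $p'$ gives a decomposition with the same combinatorics and the same vertical lengths.

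So $p$ and $p'$ differ only in the lengths of the horizontal edges. These lengths are positive, and the only constraint on them is that the top and bottom of each rectangle have equal length. Linear interpolation gives the required path.
\end{proof}

\begin{proof}[Proof of Lemma \ref{wall}]
We begin with an observation. Suppose that $p\in\Lambda$ has a double zero, with associated function $w$. For regular $\theta$ near $\theta_0$, Lemma \ref{leaf} shows that $\im w(q_{H_\theta}(X))$ is constant as $X$ ranges over a small ball around the surface underlying $p$. Let $\theta\to\theta_0$. Since $w(p)=0$, we find that
\begin{equation}\label{real}
w\text{ is real on }\Lambda\text{ near }p .
\end{equation}

\smallskip
(i) The space $\Lambda$ is connected, so by hypothesis it is not contained in $\cQ_1$. Choose a path $p(r)$ in $\Lambda$, for $0\leq r\leq1$, which starts at $q_{\theta_0}$ and leaves $\cQ_1$ for the first time at $r=1$. By Lemma \ref{leaf}, the graph $\Gamma$ of horizontal saddle connections of $p(r)$ is the same for all $r<1$. By genericity the classes of its edges are proportional over $\bQ$. The ratios of their lengths are therefore independent of $r$.

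The total order of the zeros in a component of the graph of horizontal saddle connections is invariant under Whitehead moves. If $p(1)$ had a zero of order at least $3$, some component of $\Gamma$ would have at least three vertices, contrary to Lemma \ref{indep}. So $p(1)$ has a double zero. By \eqref{real}, for $r$ near $1$ the short saddle connection near this zero is horizontal. Its length tends to $0$. Hence the lengths of all edges of $\Gamma$ tend to $0$.

A cycle in $\Gamma$ would be a closed geodesic for a nonpositively curved flat metric, and would thus be essential. But the lengths of essential curves are bounded below along a compact path in $\cQ$. So $\Gamma$ is a forest, and Lemma \ref{indep} shows that it has exactly one edge $\sigma$.

\smallskip
(ii) By (i), the class $H_{\theta_0}$ has at most three representatives up to isotopy. They are the given one, the one obtained by collapsing $\sigma$, and the other resolution of the resulting four-pronged singularity. The set $\Lambda\cap\cQ_1$ consists of the differentials which realize the first or the third. Call these two subsets $\Lambda_+$ and $\Lambda_-$. Each is open by Lemma \ref{leaf} and connected by Lemma \ref{convex}. Their union is not connected, so they are its two components.

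\smallskip
(iii) By (F2), the vertical foliation identifies $\Lambda$ with an open subset of $\MF$. Regular foliations are dense, so $\Lambda_+\cup\Lambda_-$ is dense in $\Lambda$. Since $\Lambda$ is connected, the closures of $\Lambda_+$ and $\Lambda_-$ meet at some point $p_0$. This point lies in neither of the two disjoint open sets, so it realizes the collapsed representative. It therefore has one double zero, and all its other zeros are simple. The last assertion is \eqref{real}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ara} S.~Ju.~Arakelov, \emph{Families of algebraic curves with fixed degeneracies}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971).

\bibitem{BG} B.~Bakker, S.~Grushevsky, \emph{The asymptotic slopes of $\overline{\mathcal M}_g$ and $\overline{\mathcal A}_g$}, arXiv:2612.02343.

\bibitem{Ber} L.~Bers, \emph{Spaces of degenerating Riemann surfaces}, in Discontinuous Groups and Riemann Surfaces, Ann. of Math. Studies 79, 1974.

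\bibitem{BS} T.~Bridgeland, I.~Smith, \emph{Quadratic differentials as stability conditions}, Publ. Math. IH\'ES 121 (2015).

\bibitem{BIW} M.~Burger, A.~Iozzi, A.~Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. 172 (2010).

\bibitem{CM} D.~Chen, M.~M\"oller, \emph{Quadratic differentials in low genus: exceptional and non-varying strata}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem{Del} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. 67 (1987).

\bibitem{EKZ} A.~Eskin, M.~Kontsevich, A.~Zorich, \emph{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES 120 (2014).

\bibitem{Fal} G.~Faltings, \emph{Arakelov's theorem for abelian varieties}, Invent. Math. 73 (1983).

\bibitem{FLP} A.~Fathi, F.~Laudenbach, V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

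\bibitem{GM} F.~Gardiner, H.~Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem{Gol} W.~Goldman, \emph{Topological components of spaces of representations}, Invent. Math. 93 (1988).

\bibitem{Ham} U.~Hamenst\"adt, \emph{Signatures of surface bundles and Milnor Wood inequalities}, arXiv:1206.0263.

\bibitem{HaM} J.~Harris, D.~Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982).

\bibitem{HK} J.~Hubbard, S.~Koch, \emph{An analytic construction of the Deligne--Mumford compactification of the moduli space of curves}, J. Differential Geom. 98 (2014).

\bibitem{HM} J.~Hubbard, H.~Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).

\bibitem{Kel} B.~Keller, \emph{On cluster theory and quantum dilogarithm identities}, in Representations of Algebras and Related Topics, Eur. Math. Soc., 2011.

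\bibitem{KMS} S.~Kerckhoff, H.~Masur, J.~Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).

\bibitem{KZ} D.~Korotkin, P.~Zograf, \emph{Tau function and the Prym class}, Contemp. Math. 593 (2013).

\bibitem{Kot} D.~Kotschick, \emph{Signatures, monopoles and mapping class groups}, Math. Res. Lett. 5 (1998).

\bibitem{LLZ} C.-C.~M.~Liu, K.~Liu, J.~Zhou, \emph{A proof of a conjecture of Mari\~no--Vafa on Hodge integrals}, J. Differential Geom. 65 (2003).

\bibitem{Liu} K.~Liu, \emph{Geometric height inequalities}, Math. Res. Lett. 3 (1996).

\bibitem{Ree} M.~Rees, \emph{An alternative approach to the ergodic theory of measured foliations on surfaces}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem{Sco} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978); correction, 32 (1985).

\bibitem{Tan} S.-L.~Tan, \emph{The minimal number of singular fibers of a semistable curve over $\bP^1$}, J. Algebraic Geom. 4 (1995).

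\bibitem{Voj} P.~Vojta, \emph{Diophantine inequalities and Arakelov theory}, appendix to S.~Lang, Introduction to Arakelov Theory, Springer, 1988.

\end{thebibliography}

\end{document}
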